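\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{deff}[theorem]{Definition}
\newtheorem{expl}[theorem]{Example}
\newtheorem{nexpl}[theorem]{Non-example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\inn}[1]{\langle #1\rangle}
\newcommand{\Ro}{\mathring{R}}

\begin{document}
\title[Fiber powers and Einstein metrics]{Every closed manifold is a factor of a closed Einstein manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be any closed connected smooth manifold. We prove that there is a simply connected complex projective threefold $F$ such that $M\times F^N$ carries an Einstein metric for every sufficiently large $N$. The proof has two parts. First, if a closed manifold parametrizes all of the deformations of a semistable negative Einstein metric which are invariant under a finite group, then the high fiber powers of this family admit Einstein metrics. The small parameter is $1/N$, so the analysis rests on estimates which are independent of the dimension. Second, using branched covers of plane arrangements, we show that every closed manifold parametrizes such a family, which is moreover trivial as a smooth bundle.
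\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\cF\to M$ be a smooth fiber bundle whose base $M$ and fiber $F$ are closed and connected. Let $G$ be a finite group which acts on $\cF$ and preserves each fiber. Suppose that the fibers carry a smooth family of $G$-invariant metrics $g_p$, $p\in M$, with
\begin{align}
Ric(g_p)=-g_p .
\end{align}
Let $L_g=\nabla^*\nabla-2\Ro$ be the linearized Einstein operator on symmetric $2$-tensors. The family has a canonical horizontal distribution, and differentiating along it gives a linear map
\begin{align}
\label{ks}
\kappa:T_pM\longrightarrow(\ker L_{g_p})^G
\end{align}
to the invariant infinitesimal Einstein deformations of the fiber (see Lemma~\ref{lift}).

\begin{deff}
The family is \emph{admissible} if, for every $p\in M$, the operator $L_{g_p}$ is nonnegative on $G$-invariant tensors and \eqref{ks} is an isomorphism.
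\end{deff}

Consider the $N$th fiber power
\[
X_N=\cF\times_M\cdots\times_M\cF ,
\]
which is a bundle over $M$ with fiber $F^N$, and let $pr_j:X_N\to\cF$ be the projections. For an admissible family, an approximate Einstein metric on $X_N$ is obtained as follows. Given $\xi,\xi'\in T_pM$, put $e(\xi,\xi')=\inn{\kappa_\xi,\kappa_{\xi'}}$, which is a function on the fiber. Define $w(\xi,\xi')$ by solving
\begin{align}
\label{weq}
w-\tfrac12\Delta_{g_p}w=e .
\end{align}
Since $\kappa$ is injective, the strong maximum principle shows that $w$ is positive definite. Let $g_{\cF}$ be the orthogonal sum of $w$ on the horizontal spaces and $g_p$ on the vertical spaces, and set
\begin{align}
\label{gN}
g_N=\sum_{j=1}^N pr_j^*\,g_{\cF}.
\end{align}
This metric stretches $M$ by a factor of order $\sqrt N$, so the curvature of $M$ becomes negligible and each copy of $F$ varies slowly. However, the $N$ slow variations add up to a horizontal Ricci curvature of order one, and \eqref{weq} gives it the right value.

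\begin{theorem}
\label{thm1}
Let $\cF\to M$ be an admissible family. For all sufficiently large $N$, the manifold $X_N$ has a metric $\hat g_N$ with
\[
Ric(\hat g_N)=-\hat g_N,\qquad |\hat g_N-g_N|_{g_N}\le N^{-1/4}.
\]
\end{theorem}

On a closed manifold, infinitesimal Einstein deformations usually obstruct the passage from an approximate solution to an exact one. For the desingularization of orbifolds, the first obstruction was computed by Biquard \cite{Biquard} and Morteza--Viaclovsky \cite{MV}; see also \cite{Ozuch, Yao}. As explained in \cite{MV}, existence in the compact case would require infinitely many obstructions to vanish. The situation in Theorem~\ref{thm1} is different. The permutations of the factors reduce the deformations of $F^N$ to those which move all of the factors together, and these are reparametrizations of $M$. Consequently no obstruction remains. The difficulty is instead that $\dim X_N\to\infty$, so that the usual Sobolev and Schauder constants are not controlled.

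For holomorphic families, the analogue of \eqref{weq} is Schumacher's formula for the curvature of the relative canonical bundle \cite{Schumacher}. The use of high fiber powers to gain positivity is familiar in algebraic geometry \cite{Abramovich}. Adiabatic limits were used in K\"ahler geometry by Fine \cite{Fine}, and the effect of varying flat fibers on the Ricci tensor of the base appears in the work of Lott \cite{Lott}. Theorem~\ref{thm1} requires no complex structure, and $M$ may be odd-dimensional or non-orientable.

\subsection{Einstein metrics on products}
A basic question in the subject is whether every closed manifold of dimension at least five admits an Einstein metric \cite{Besse}. Our main result is that the answer is positive, in every dimension, after taking the product with a simply connected manifold.

\begin{theorem}
\label{thm2}
Let $M$ be a closed connected smooth manifold. There exists a simply connected smooth complex projective threefold $F$, with ample canonical bundle, such that $M\times F^N$ admits a metric with $Ric(g)=-g$ for all sufficiently large $N$.
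\end{theorem}

Thus no obstruction to Einstein metrics can persist under products with all simply connected closed manifolds. Earlier constructions of closed Einstein manifolds need special topology. For a negative Einstein constant, the principal sources are locally symmetric spaces, K\"ahler manifolds \cite{Aubin, Yau}, and Dehn fillings and branched covers of hyperbolic manifolds \cite{Anderson, FP}. For recent constructions with positive constant in dimension four, see \cite{CS, LS, Ozuch2}.

\begin{expl}
Taking $M=S^3$ gives closed simply connected Einstein manifolds of odd dimension with negative scalar curvature. We know of no such example in the literature. Taking $M=S^1$ gives closed negative Einstein manifolds which have fundamental group $\Z$ and admit a smooth free circle action.
\end{expl}

\begin{expl}
The manifold $M$ need not admit any Einstein metric. For instance, it can be $S^1\times S^2$, or a four-manifold which violates the Hitchin--Thorpe inequality. It can also be any exotic sphere, or any of the desingularized orbifolds for which the gluing in \cite{MV} is obstructed.
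\end{expl}

\begin{nexpl}
The sign in Theorem~\ref{thm2} cannot be changed. If $\pi_1(M)$ is not virtually abelian, then by the Cheeger--Gromoll theorem no closed manifold $M\times M'$ has a metric of nonnegative Ricci curvature.
\end{nexpl}

Both $F$ and the lower bound for $N$ depend on $M$. The theorem does not decide whether $M$ itself admits an Einstein metric.

To deduce Theorem~\ref{thm2}, we realize $M$ as a compact component of a real moduli space. The method descends from Nash's theorem \cite{Nash}, the encoding of equations by incidences \cite{Mnev, KM}, and the abelian covers of Hirzebruch and Pardini \cite{Hirzebruch, Pardini}. Vakil \cite{Vakil} combined the last two ideas to prescribe singularities of moduli spaces up to smooth factors. Here we need an entire compact component with no extra parameters, a smoothly trivial family, and a simply connected fiber, so we give the construction in full.

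The paper is organized as follows. Section~\ref{approx} estimates the curvature of $g_N$. Section~\ref{linear} contains the main linear estimate, and Theorem~\ref{thm1} is proved in Section~\ref{solution}. In Section~\ref{arr} we construct a family of plane arrangements parametrized by $M$. This is used in Section~\ref{completion} to prove Theorem~\ref{thm2}.

\section{The approximate metric}
\label{approx}

Our conventions are $\Delta=tr\,\nabla^2$ and $\Ro(h)_{ij}=R_{ikjl}h^{kl}$, with $\Ro(g)=Ric$. The norm of a tensor is the square root of the sum of the squares of its components in an orthonormal frame. Constants $C,c>0$ never depend on $N$.

If some indices of $S$ are contracted with some indices of $T$, the result has norm at most $|S||T|$, in any dimension. In contrast, a trace over two indices of a single tensor can cost a factor of order $\sqrt N$. All traces over the fibers will therefore be computed explicitly.

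\subsection{Infinitesimal Einstein deformations}
\begin{lem}
\label{lift}
Each $\xi\in T_pM$ has a unique lift $\tilde\xi$ along the fiber for which the vertical tensor $\kappa_\xi=\frac12\mathcal L_{\tilde\xi}\,g$ is trace-free and divergence-free. The lift is $G$-invariant, it is smooth and linear in $\xi$, and $L_{g_p}\kappa_\xi=0$.
\end{lem}
\begin{proof}
Let $B=\delta+\frac12d\,tr$ be the Bianchi operator. For any lift, differentiating the Einstein equation gives $\frac12L\kappa=\delta^*B\kappa$. Adding a vertical field $v$ to the lift adds $\delta^*v$ to $\kappa$, and $B\delta^*=\frac12(\nabla^*\nabla+1)$ is invertible. So exactly one lift has $B\kappa=0$. For this lift $L\kappa=0$. Taking the trace gives $(-\Delta+2)\,tr\,\kappa=0$, so $tr\,\kappa=0$ and $\delta\kappa=0$. The remaining statements follow from uniqueness and elliptic regularity.
\end{proof}

\subsection{Tensors on the fiber power}
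We work over one of finitely many charts of $M$, with coordinates $p^a$, and put $x^a=\sqrt N\,p^a$. Points of $X_N$ are written $z=(p,y_1,\dots,y_N)$. There is an orthogonal splitting
\[
TX_N=H\oplus V,\qquad V=V_1\oplus\dots\oplus V_N .
\]
Let $Z_a\in H$ be the lift of $\partial/\partial x^a$. For a function $\varphi$ on $\cF$, define its \emph{average} by $\bar\varphi=N^{-1}\sum_jpr_j^*\varphi$. A \emph{diagonal} tensor is one of the form $\sum_jpr_j^*\tau$, where $\tau$ is a vertical covariant tensor of positive degree on $\cF$, independent of $N$. Put
\[
K_a=N^{-1/2}\sum_jpr_j^*\kappa_a,\qquad
S_{ab}=\tfrac12[Z_a,Z_b]-\tfrac12\nabla^V\bar w_{ab},
\]
where a superscript $V$ refers to the product metric on the fiber $F^N$. Then
\[
g_N(Z_a,Z_b)=\bar w_{ab},\qquad \inn{K_a,K_b}=\bar e_{ab},
\]
and $NS_{ab}$ is diagonal. The matrix $\bar w_{ab}$ and its inverse $\bar w^{ab}$ are uniformly bounded. For vertical $U$, the Koszul formula gives
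\begin{align}
\label{koszul}
\nabla_UZ_a=K_aU-\bar w^{bc}\inn{S_{ab},U}Z_c,\qquad
\nabla_{Z_a}Z_b=S_{ab}+\Gamma_{ab}^cZ_c ,
\end{align}
where $\sqrt N\,\Gamma_{ab}^c$ is a fixed smooth function of finitely many averages. Since $tr\,K_a=0$, the fibers are minimal.

We write $T=O(N^{s})$ if $|\nabla^rT|\le C_rN^{s}$ for every $r\ge0$.

\begin{lem}
\label{diag}
Let $T$ be diagonal. If at least one, but not all, of the indices of $T$ are contracted with a tensor $S$, then
\begin{align}
\label{contr}
|T*S|\le C|S| .
\end{align}
Furthermore $T=O(N^{1/2})$, $\nabla_{Z_a}T=O(1)$, and $d\bar\varphi=O(N^{-1/2})$. If $T$ has degree at least two, then $\nabla T$ is the sum of a diagonal tensor and a tensor which is $O(1)$.
\end{lem}
\begin{proof}
The $j$th summand of $T*S$ has a free index in $V_j$, so the summands are orthogonal. It involves only those components of $S$ whose contracted indices lie in $V_j$. This proves \eqref{contr}. Similarly $|T|\le C\sqrt N$.

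Let $D$ be the connection with $DZ_a=0$ which agrees on $V$ with the vertical projection of $\nabla$. Along the fibers $D$ is $\nabla^V$, and $D_{Z_a}U=[Z_a,U]+K_aU$. So $D$ preserves $V_j$, where it is the pullback of a fixed connection over $\cF$. Hence the vertical part of $DT$ is diagonal, and so is $\sqrt N\,D_{Z_a}T$. Also $N\,d^V\bar\varphi$ is diagonal, and $\sqrt N\,Z_a\bar\varphi$ is an average. This proves the remaining claims with $D$ in place of $\nabla$.

By \eqref{koszul}, the tensor $\nabla-D$ is bounded with all of its $D$-derivatives, and $\nabla_{Z_a}-D_{Z_a}$ satisfies the same bounds with a factor $N^{-1/2}$. So the claims also hold for $\nabla$, using \eqref{contr} for the last one.
\end{proof}

In particular, $K_a=O(1)$. The tensors $S_{ab}$, $\nabla_{Z_a}K_b$ and the compositions $K_aK_b$ are all $O(N^{-1/2})$.

\begin{prop}
\label{curv}
The error $E=Ric(g_N)+g_N$ is $O(N^{-1/2})$. Each $\nabla^rRm$ is the sum of a diagonal tensor and a tensor which is $O(1)$. If $h$ is a symmetric $2$-tensor and $k$ is its restriction to $V$, then
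\begin{align}
\label{Rh}
\big|\Ro h-\Ro^Vk+\bar w^{ab}\inn{K_a,k}K_b\big|\le CN^{-1/2}|h| .
\end{align}
\end{prop}
\begin{proof}
The vertical components of the curvature are given by the Gauss equation
\begin{align}
\label{gauss}
R_{ikjl}=R^V_{ikjl}-\bar w^{ab}(K_{aij}K_{bkl}-K_{ail}K_{bkj}).
\end{align}
By \eqref{koszul}, for vertical $U,U'$ the vertical part of $R(U,U')Z_a$ is
\begin{align}
\label{codazzi}
(\nabla^V_UK_a)U'-\bar w^{bc}\inn{S_{ab},U'}K_cU-(U\leftrightarrow U').
\end{align}
The components with at least two horizontal indices are determined by the Bianchi identity and the general formula
\begin{align}
\label{riccati}
R(\,\cdot\,,Z_a)Z_b=\nabla(\nabla_{Z_a}Z_b)-\nabla_{Z_a}(\nabla Z_b)-\nabla Z_b\circ\nabla Z_a .
\end{align}
They are $O(N^{-1/2})$, because $\nabla Z_a=K_a+O(N^{-1/2})$ and $\nabla_{Z_a}Z_b=O(N^{-1/2})$. Lemma~\ref{diag} now gives \eqref{Rh} and the claim about $\nabla^rRm$.

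We next compute the Ricci tensor. Horizontal traces have a bounded number of terms, and contribute $O(N^{-1/2})$. Since $K_a$ is trace-free and divergence-free on the fibers, the vertical trace of \eqref{gauss} is $-g_N|_V+\bar w^{ab}K_aK_b$, and that of \eqref{codazzi} is $\bar w^{bc}K_cS_{ab}$. This gives the estimate for the vertical and mixed components of $E$.

The fields $Z_a$ preserve the volume densities of the fibers, so $[Z_a,Z_b]$ is divergence-free on each fiber. Also $\operatorname{div}Z_b=O(N^{-1/2})$. The trace of \eqref{riccati} is therefore
\[
Ric(Z_a,Z_b)=-\tfrac12\Delta^V\bar w_{ab}-\bar e_{ab}+O(N^{-1/2}),
\]
which equals $-\bar w_{ab}+O(N^{-1/2})$ by \eqref{weq}.
\end{proof}

\section{Linearized equation on the fiber power}
\label{linear}

The group generated by $G^N$ and the permutations of the factors acts isometrically on $(X_N,g_N)$. Tensors fixed by this group will be called \emph{invariant}. We write $L=L_{g_N}$, and $o(1)$ denotes a quantity whose norm tends to zero uniformly as $N\to\infty$. This section is devoted to the following estimate.

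\begin{prop}
\label{main}
Let $h=h_N$ be invariant symmetric $2$-tensors on $X_N$, for a sequence $N\to\infty$. If $|h|+|\nabla h|+|\nabla^2h|\le C$ and $Lh=o(1)$, then $h=o(1)$.
\end{prop}

\subsection{A triangular system}
Write $h=k+\eta+\zeta$ for the vertical, mixed and horizontal parts of $h$. Let $\nabla^0$ be the direct sum of the metric connections induced on $H$ and $V$. Put $m_a=\inn{K_a,k}$, and let $\lambda\ge0$ be the least eigenvalue of $\bar w^{-1}\bar e$.

\begin{lem}
Under the hypotheses of Proposition~\ref{main},
\begin{align}
\label{keq}
\bar w^{ab}(\nabla^0)^2k(Z_a,Z_b)-L^Vk&=2\bar w^{ab}m_aK_b+o(1),\\
\label{b0}
\tfrac12\Delta|k|^2&\ge|\nabla^0k|^2-C|k|^2-o(1),\\
\label{b1}
\tfrac12\Delta|\eta|^2&\ge|\nabla^0\eta|^2+\lambda|\eta|^2-C|\nabla^0k|-o(1),\\
\label{b2}
\tfrac12\Delta|\zeta|^2&\ge\lambda|\zeta|^2-C|\nabla^0\eta|-o(1).
\end{align}
\end{lem}
\begin{proof}
The form $A=\nabla-\nabla^0$ takes values in skew endomorphisms which exchange $H$ and $V$. It is given by $A_UZ_a=K_aU$ and $A_{Z_a}Z_b=S_{ab}$. Its divergence is $O(N^{-1/2})$. Indeed, the terms containing $\delta^VK_a$ or the mean curvature vanish, and every other term contains a factor which is $O(N^{-1/2})$. So for a vertical orthonormal frame $U_i$,
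\[
\nabla^*\nabla h=(\nabla^0)^*\nabla^0h-2\sum_iA_{U_i}\nabla^0_{U_i}h-\sum_iA_{U_i}A_{U_i}h+o(1).
\]
In these two sums, each factor $K_a$ has the index $i$ contracted. If its other index is free, the term is $o(1)$ by \eqref{contr}. Three kinds of terms remain:
\begin{itemize}
\item first order terms which turn a vertical index into a horizontal one, contributing at most $C|\nabla^0k|$ to the mixed part and $C|\nabla^0\eta|$ to the horizontal part;
\item the action of $\bar w^{-1}\bar e$ on each horizontal index of $h$, with a positive sign;
\item terms $\inn{K_aK_b,k}$, which are $o(1)$.
\end{itemize}
Together with \eqref{Rh} and the minimality of the fibers, the vertical part of $Lh=o(1)$ gives \eqref{keq}. The three inequalities follow by pairing the three parts of $Lh$ with $k$, $\eta$ and $\zeta$.
\end{proof}

\subsection{Reduction to the fibers}
The operator $L^V$ has a kernel, and does not satisfy a useful pointwise maximum principle. We will use its product structure by following the fibers along a random path in the base.

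Fix $z=(p_0,y_1,\dots,y_N)$. All of the estimates below are uniform in $z$, and in $t$ in a bounded interval $[0,T]$. Let $\mu$ be the normalized volume measure of $g_{p_0}$. Choose coordinates centered at $p_0$ for which $\int e_{ab}\,d\mu=\delta_{ab}$. Trivialize $\cF$ near $p_0$ by horizontal transport along rays. This is $G$-equivariant, and it induces a trivialization of $X_N$.

Let $\partial_a=\partial/\partial x^a$ in this trivialization. Then $\sqrt N(Z_a-\partial_a)$ is diagonal and vanishes over $p_0$. On the region $|p|\le N^{-1/4}$ it follows that $Z_a-\partial_a=o(1)$ and $\nabla_{\partial_a}\partial_b=o(1)$. On $V$, the difference $\sqrt N(\nabla^0_{\partial_a}-\partial_a)$ is a diagonal endomorphism. Consequently, in this region,
\begin{align}
\label{coords}
\begin{split}
(\nabla^0)^2k(Z_a,Z_b)&=\partial_a\partial_bk+o(1),\\
\Delta f&=\Delta^Vf+\bar w^{ab}\partial_a\partial_bf+o(1),
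\end{split}
\end{align}
for any functions $f$ with $|f|+|\nabla f|+|\nabla^2f|\le C$.

For a function $\varphi$ on $\cF$, put
\[
\varphi(t)=\frac1N\sum_j\big(\exp(t\Delta_{g_{p_0}})\varphi(p_0,\cdot)\big)(y_j).
\]
This defines matrices $w(t)$ and $e(t)$. They are bounded, $w(t)\ge c$, and
\begin{align}
\label{ode}
w'(t)=2w(t)-2e(t),\qquad e(t)\ge c_\tau>0\quad\text{for }t\ge\tau>0 .
\end{align}
The first relation is \eqref{weq}. The second follows from the positivity of the heat kernel.

Let $x_t$ be the diffusion in $\R^{\dim M}$ which starts at $0$ and has generator $w(t)^{ab}\partial_a\partial_b$, stopped when $|x_t|=N^{1/4}$. The probability that it stops before time $T$ is $o(1)$. Put $p_t=N^{-1/2}x_t$, so that $|p_t|\le N^{-1/4}$. Given this path, let $y_j(t)$ be independent diffusions on $F$, with generator $\Delta_{g_{p_t}}$ and $y_j(0)=y_j$. Write $z_t=(p_t,y_1(t),\dots,y_N(t))$.

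Given the path, $\bar\varphi(z_t)$ has mean $\varphi(t)+o(1)$ and variance at most $C/N$. Therefore
\begin{align}
\label{lln}
\EE\,|\bar\varphi(z_t)-\varphi(t)|^2=o(1).
\end{align}
It\^o's formula, \eqref{coords} and \eqref{lln} show that for $f$ as above,
\begin{align}
\label{ito}
\EE f(z_t)=f(z)+\int_0^t\EE\,\Delta f(z_s)\,ds+o(1).
\end{align}

We also need a version of \eqref{ito} for vertical tensors. Fix the path $p_t$. For a symmetric $2$-tensor $k$ on $F^N$, solve $\partial_sk_s=L^V_{p_s}k_s$ backwards in time from $k_t=k$, and put $\mathcal P_tk=k_0$. Define $Q_t$ on functions in the same way, using $-\Delta^V_{p_s}$. Thus $(Q_tf)(y)$ is the conditional expectation of $f(y(t))$. In the next lemma, the norms and $K_a$ are taken at $p_0$. Note that $K_a(p_t)-K_a(p_0)=o(1)$.

\begin{lem}
\label{prop}
The following hold uniformly in the path.
\begin{enumerate}
\item $|\mathcal P_tk|^2\le e^{Ct}Q_t|k|^2$.
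\item If $|f|+|df|\le C$, then $\mathcal P_t(fK_a)=(Q_tf)K_a+o(1)$.
\item If $k$ is invariant, $|k|\le1$ and $T$ is large, then at each point $\mathcal P_Tk$ lies within $Ce^{-cT}+o(1)$ of the span of the $K_a$. Here $C$ and $c$ do not depend on $T$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $k_{jl}$ be the component of $k$ in $V_j^*\otimes V_l^*$. The operator $L^V$ preserves this decomposition. On $k_{jj}$ it acts as $L_{g_p}$ in the variable $y_j$. On $k_{jl}$, for $j\ne l$, it acts as the rough Laplacian $\nabla^*\nabla$ on $1$-forms in each of $y_j$ and $y_l$. In all other variables it acts as $-\Delta_{g_p}$.

Express these operators using the connection of $g_{p_0}$. The additional terms of order zero and one involve at most two variables, so they are bounded independently of $N$. Along a solution, the Cauchy--Schwarz inequality then gives
\[
(\partial_s+\Delta^V_{p_s})|k_{jl}|^2\ge-C|k_{jl}|^2 .
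\]
Summing over $j,l$ and applying the maximum principle proves (1).

Let $f_s$ be the scalar solution with $f_t=f$. The same argument applies to $df_s$, and shows that it is bounded for $t\le T$. We have
\[
(\partial_s-L^V_{p_s})(f_sK_a)=-f_sL^V_{p_s}K_a+2\nabla^V_{\nabla f_s}K_a .
\]
The first term is $o(1)$ because $L^V_{p_0}K_a=0$, and the second is $o(1)$ by \eqref{contr}. Duhamel's formula and (1) give (2).

For (3), first consider a single factor with $T$ fixed. As $N\to\infty$, the integral kernels of the evolution operators converge uniformly to the heat kernels of $g_{p_0}$ at time $T$. This follows from Duhamel's formula, since the coefficients converge in $C^\infty(F)$, uniformly in time. Up to errors bounded by $Ce^{-cT}$, the kernels with respect to $\mu$ are therefore as follows, for large $N$:
\begin{itemize}
\item $1$ on functions;
\item $0$ on $1$-forms, since $Ric<0$ excludes parallel $1$-forms;
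\item $\sum_a\kappa_a(y)\otimes\kappa_a(y')$ on symmetric $2$-tensors, after averaging over $G$.
\end{itemize}
The last statement uses admissibility. The constants are uniform in $p_0$, because $M$ is compact and the kernels of the operators have constant dimension.

Let $\nu$ be the probability measure on $F^N$ given by $\int f\,d\nu=(Q_Tf)(y)$. It is a product of measures whose densities differ from $1$ by at most $Ce^{-cT}$. Put $\xi_j^a=\int\inn{\kappa_a(y'_j),k_{jj}(y')}\,d\nu(y')$. Then
\begin{align}
\label{block}
\big|(\mathcal P_Tk)_{jl}(y)-\delta_{jl}\,\xi_j^a\kappa_a(y_j)\big|\le Ce^{-cT}\int|k_{jl}|\,d\nu .
\end{align}
Exchanging the first and $j$th factors preserves $k$, and multiplies $\nu$ by a density which differs from $1$ by at most $Ce^{-cT}$. Hence
\[
|\xi_j^a-\xi_1^a|\le Ce^{-cT}\int|k_{jj}|\,d\nu ,
\]
and \eqref{block} remains true with $\xi_1^a$ in place of $\xi_j^a$. Squaring, summing over $j,l$ and using Jensen's inequality, we obtain
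$|\mathcal P_Tk-\sqrt N\,\xi_1^aK_a|\le Ce^{-cT}$ at $y$.
\end{proof}

\subsection{Proof of Proposition~\ref{main}}
Let $\mathcal P_tk$ now stand for $\mathcal P_t(k(p_t,\cdot))$, evaluated at $(y_1,\dots,y_N)$. The operator $\mathcal P_t$ depends only on the path up to time $t$, and $\partial_t\mathcal P_t=-\mathcal P_tL^V_{p_t}$. Apply It\^o's formula to $\mathcal P_tk$, and use \eqref{keq}, \eqref{coords}, \eqref{lln} and parts (1) and (2) of Lemma~\ref{prop}. The result is
\begin{align}
\label{rep}
k(z)=\EE\,\mathcal P_tk-2K_b(z)\int_0^t\EE\,(\bar w^{ab}m_a)(z_s)\,ds+o(1).
\end{align}
Take $t=T$ and use part (3) of the lemma. Since $T$ is arbitrary,
\begin{align}
\label{span}
\operatorname{dist}\big(k,\ \operatorname{span}\{K_a\}\big)=o(1)\quad\text{on }X_N .
\end{align}

Next, fix $\theta>0$ and suppose that $\bar e(z)\ge\theta$. Since $e'(t)$ is bounded, \eqref{ode} gives $\theta'>0$, depending only on $\theta$, with $e(t)\ge2\theta'$ for all $t\ge0$. Define $\xi=\bar e^{-1}m$ where $\bar e\ge\theta'$. Extend $\xi$ by a cutoff in $\bar e$, so that $\xi$ and its gradient are bounded. By \eqref{span}, we have $k=\xi^aK_a+o(1)$ where $\bar e\ge\theta'$. By \eqref{lln}, the point $z_t$ lies in this set with probability $1-o(1)$.

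Put $v(t)=\EE\,\xi(z_t)$. Then $\EE\,\mathcal P_tk=v^a(t)K_a(z)+o(1)$. The tensors $K_a(z)$ are uniformly independent, so \eqref{rep} becomes
\[
v(t)=v(0)+2\int_0^tw(s)^{-1}e(s)v(s)\,ds+o(1).
\]
By \eqref{ode}, an exact solution of $v'=2w^{-1}ev$ satisfies $(wv)'=2wv$. Gronwall's inequality gives
\[
w(T)v(T)=e^{2T}w(0)v(0)+o(1).
\]
The left side is bounded independently of $T$. Hence $v(0)=o(1)$, which shows that $k=o(1)$ on $\{\bar e\ge\theta\}$.

Now let $z$ be arbitrary, and fix a small $\tau>0$. By \eqref{ode} and \eqref{lln}, we have $\bar e(z_\tau)\ge c_\tau/2$ with probability $1-o(1)$. So $\EE|k(z_\tau)|^2=o(1)$, and \eqref{rep} gives $|k(z)|\le C\tau+o(1)$. We conclude that $k=o(1)$ on $X_N$.

It remains to treat $\eta$ and $\zeta$. By \eqref{b0} and \eqref{ito}, we have $\int_0^T\EE|\nabla^0k|^2(z_t)\,dt=o(1)$. Put $f(t)=\EE|\eta|^2(z_t)$, and let $\lambda(t)$ be the least eigenvalue of $w(t)^{-1}e(t)$. Then \eqref{b1} gives
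\begin{align}
\label{eta}
f(t)\ge f(0)+2\int_0^t\big(\EE|\nabla^0\eta|^2(z_s)+\lambda(s)f(s)\big)ds-o(1).
\end{align}
Here $\lambda(s)\ge0$, and $\lambda(s)\ge c$ for $s\ge1$. So $f(s)\ge f(0)-o(1)$, and therefore
\[
C\ge f(T)\ge2c(T-1)f(0)-o(1).
\]
Since $T$ is arbitrary, $\eta=o(1)$. Then \eqref{eta} shows that $\int_0^T\EE|\nabla^0\eta|^2(z_t)\,dt=o(1)$. The same argument, applied to \eqref{b2}, gives $\zeta=o(1)$. \qed

\section{Solution of the Einstein equation}
\label{solution}

Let $\hat g=g_N+h$. Let $W^k=\hat g^{ij}(\hat\Gamma^k_{ij}-\Gamma^k_{ij})$ be the DeTurck vector field, and define
\[
\Phi(h)=2Ric(\hat g)+2\hat g-\mathcal L_W\hat g .
\]
Identify $2$-tensors with endomorphisms using $g_N$, and put $h'=h(1+h)^{-1}$. Shi's formula \cite[Lemma 2.1]{Shi} then reads
\begin{align}
\label{shi}
\Phi(h)=-\hat g^{ij}\nabla_i\nabla_jh+\{1+h,\,E-\Ro h'\}-\mathcal Q ,
\end{align}
where the braces denote the anticommutator and, with all indices ranging over $TX_N$,
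\begin{align*}
\mathcal Q_{ij}=\hat g^{ab}\hat g^{pq}\big(&\tfrac12\nabla_ih_{pa}\nabla_jh_{qb}+\nabla_ah_{jp}\nabla_qh_{ib}-\nabla_ah_{jp}\nabla_bh_{iq}\\
&-\nabla_jh_{pa}\nabla_bh_{iq}-\nabla_ih_{pa}\nabla_bh_{jq}\big).
\end{align*}
The important point is that no factor $\nabla h$ is traced with itself. So for $|h|\le\frac14$,
\begin{align}
\label{quad}
|\Phi(h)-Lh|\le C\big(|E|+|h|^2+|\nabla h|^2+|h||\nabla^2h|\big).
\end{align}
Set $\epsilon=N^{-1/4}$, and consider the equations
\begin{align}
\label{homotopy}
(1-s)Lh+s\Phi(h)=0,\qquad 0\le s\le1 .
\end{align}

\begin{lem}
\label{bern}
If $N$ is large, every smooth solution of \eqref{homotopy} with $|h|\le\epsilon$ satisfies $|\nabla h|+|\nabla^2h|\le C\epsilon$.
\end{lem}
\begin{proof}
We use Bernstein's method as in \cite{Shi}, checking that the dimension does not enter. Let $a=1-sh'$ and $\mathcal D=a^{ij}\nabla_i\nabla_j$. The equation has the form $\mathcal Dh=\mathcal N_s(h,\nabla h)$, with the right side given by \eqref{shi}.

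Commuting $\nabla$ with $\Delta$ produces terms containing $Ric$, $\operatorname{div}Rm$ and $Rm$. The first two are controlled by $E$ and the Bianchi identity. Every other curvature factor which arises from differentiating the equation, including those from commuting with $h'^{ij}\nabla_i\nabla_j$, has both a free index and a contracted index, and is not traced. Such factors act boundedly, by Proposition~\ref{curv} and \eqref{contr}. Therefore
\begin{align*}
|\mathcal Dh|&\le C(\epsilon+|\nabla h|^2),\\
|\mathcal D\nabla h|&\le C(\epsilon+|\nabla h|+|\nabla h|^3+|\nabla h||\nabla^2h|).
\end{align*}
Once $|\nabla h|\le C\epsilon$ is known, we also have
\[
|\mathcal D\nabla^2h|\le C(\epsilon+|\nabla^2h|+|\nabla^2h|^2+\epsilon|\nabla^3h|).
\]
Put $u_r=|\nabla^rh|^2$. For $r=1$, and then for $r=2$, we may thus assume that $u_{r-1}\le C\epsilon^2$ and
\[
\mathcal Du_{r-1}\ge u_r-C\epsilon^2,\qquad
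\mathcal Du_r\ge u_{r+1}-C(u_r^2+u_r+\epsilon^2).
\]
Let $v=b\epsilon^2+u_{r-1}$, where $b$ is a constant. The cross term in $\mathcal D(vu_r)$ is at most
\[
C\epsilon\,u_ru_{r+1}^{1/2}\le vu_{r+1}+Cb^{-1}u_r^2 .
\]
Choosing first $b$ and then $N$ large, we obtain
\[
\mathcal D(vu_r)\ge\tfrac12u_r^2-C\epsilon^2u_r-C\epsilon^4 .
\]
So $u_r\le C\epsilon^2$ at a maximum point of $vu_r$. Since $v$ is comparable to $\epsilon^2$, such a bound holds everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
We claim that for large $N$, equation \eqref{homotopy} has no invariant solution with $\max|h|=\epsilon$. Suppose that there are such solutions for a sequence $N\to\infty$. By Lemma~\ref{bern}, the tensors $h/\epsilon$ are bounded with two derivatives. Since $|E|\le C\epsilon^2$, \eqref{quad} gives $|L(h/\epsilon)|\le C\epsilon$. This contradicts Proposition~\ref{main}. The case $s=0$ of the claim shows that $L$ is injective on invariant tensors.

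Fix such an $N$, and $0<\alpha<1$. For invariant $h\in C^{1,\alpha}$ with $|h|\le\epsilon$, let $\mathcal T_s(h)$ be the solution $f$ of the linear equation
\[
(1-\mathcal D)f=h-\mathcal N_s(h,\nabla h).
\]
The operator $1-\mathcal D$ is invertible, by the maximum principle for $|f|^2$ and Schauder theory. The maps $\mathcal T_s$ form a compact homotopy on invariant tensors, and their fixed points are smooth solutions of \eqref{homotopy}.

By the claim and Lemma~\ref{bern}, for $R$ large there are no fixed points on the boundary of
\[
\{\max|h|<\epsilon,\ \|h\|_{C^{1,\alpha}}<R\}.
\]
The map $1-\mathcal T_0$ is linear and injective, so it has Leray--Schauder degree $\pm1$. Hence $\mathcal T_1$ has a fixed point. This gives $h$ with $\Phi(h)=0$ and $|h|<\epsilon$.

The metric $\hat g$ is then a closed expanding Ricci soliton. We recall the standard proof that it is Einstein. The function $\sigma=R_{\hat g}+\dim X_N$ equals $\operatorname{div}_{\hat g}W$, and satisfies
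\[
\Delta_{\hat g}\sigma+W\sigma+2|Ric(\hat g)+\hat g|^2=2\sigma .
\]
The minimum principle gives $\sigma\ge0$. Since $\sigma$ has integral zero, it vanishes, and so $Ric(\hat g)=-\hat g$.
\end{proof}

\section{From equations to arrangements}
\label{arr}

A finite set of planes in $\PP^3=\C\PP^3$ will be called a \emph{simple arrangement} if no three of the planes contain a common line. A \emph{vertex} is a point on at least three planes, and a \emph{multiple point} is a point on at least four. An \emph{infinitesimal deformation} is a first order deformation of the planes and multiple points which preserves their incidences, taken modulo infinitesimal projective transformations.

\begin{prop}
\label{family}
For every closed connected manifold $M$ there is a smooth family $\cA_p$, $p\in M$, of simple arrangements, defined by real linear forms $\ell_i^p$, with the following properties.
\begin{enumerate}
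\item The sets of planes with a common point do not depend on $p$. There are seven planes of which no four have a common point.
\item The derivative of the family identifies $T_pM\otimes\C$ with the space of infinitesimal deformations of $\cA_p$.
\item $M$ embeds in a convex open subset $\cU$ of a real affine space. Over $\cU$, the $\ell_i^p$ extend to smooth families of $C^\infty$ sections of $\mathcal O(1)$, and the multiple points extend to smooth families of distinct points, with the same incidences. Near these points the sections are linear forms defining a simple arrangement. Elsewhere their zero sets are regular and meet transversally.
\end{enumerate}
\end{prop}

Property (3) will give the smooth triviality of the bundle. We first encode $M$ by planes which are required to pass through certain prescribed points. We then add further planes which hold these points in place. Below, ``general'' means rational and outside a suitable proper algebraic subset.

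\subsection{Equations for $M$}
Call a compact connected component of the real zero set of a polynomial system \emph{clean} if it is a submanifold whose tangent spaces are the kernels of the Jacobian. The following is a version of Nash's argument \cite{Nash}.

\begin{lem}
$M$ is diffeomorphic to a clean component of a system with integer coefficients.
\end{lem}
\begin{proof}
Embed $M$ in a Euclidean space, and let $\pi$ be the projection of a compact tubular neighborhood onto $M$. Let $A_0(x)$ be the orthogonal projector onto the normal space at $\pi(x)$, and let $b_0(x)=x-\pi(x)$. Approximate these in $C^1$ by rational polynomial maps $A$ and $b$, with $A$ symmetric. Consider the following equations for $x$ and a symmetric matrix $P$:
\[
P^2=P,\qquad PA(x)=A(x)P,\qquad Pb(x)=0 .
\]
Near the graph of $A_0$, the first two say that $P$ is the spectral projector $P(x)$ of $A(x)$ for the eigenvalues near $1$. Their linearization in $P$ is injective. The section $P(x)b(x)$ of the bundle $\operatorname{im}P(x)$ is $C^1$-close to $b_0$. So it vanishes transversally, along a submanifold diffeomorphic to $M$.
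\end{proof}

Homogenize the equations with a new variable $t$. For fixed $t\ne0$, this scales the solution set by $t$. We now introduce auxiliary variables, so that the system consists of $u_1=t$, $u_2=0$, and equations of the two types
\begin{align}
\label{gates}
\text{(A)}\quad w=u+v,\qquad\qquad \text{(B)}\quad w=u+v+uv,
\end{align}
each involving three distinct variables. Equations (A) provide copies $u'=u+u_2$, sums and differences. With (B) they provide products. A condition $u=0$ is written as $u_1'=u_1+u$, where $u_1'$ is a copy of $u_1$.

Each auxiliary variable is a polynomial without constant term in $t$ and the original variables. So for small $t\ne0$, the new system has a clean component $M_t\cong M$, and $M_t$ shrinks to the origin as $t\to0$.

\subsection{The moving planes}
Fix a rational plane $\Pi\subset\PP^3$, with affine coordinates $(a,b)$. To an equation of type (A) or (B) we associate the lines
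\begin{align*}
\text{(A)}\qquad& a=u,\quad b=v,\quad a+b=w;\\
\text{(B)}\qquad& a=1+u,\quad b=2(1+v),\quad b=1+w,\quad a=2,\quad b=(1+v)a .
\end{align*}
In case (A), the three lines are concurrent exactly when the equation holds. In case (B), the second, fourth and fifth lines are always concurrent, and this determines the slope of the fifth. The first, third and fifth are concurrent exactly when the equation holds.

Move the configuration of each equation by its own general affine transformation. Its first three lines will be called \emph{terminals}. A terminal of the variable $u$ has the form $\{\psi=u\}$, where $\psi$ is an affine function.

Next we tie together the terminals $\{\psi_i=u\}$ of each variable $u$. Choose a general affine function $\phi$ and a general constant $\sigma$, and add the lines
\begin{align}
\label{wires}
\Lambda_u=\{\phi=\sigma u\},\qquad \Lambda_{u,i}=\{\phi=\sigma\psi_i\}.
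\end{align}
The $i$th terminal is concurrent with $\Lambda_u$ and $\Lambda_{u,i}$. Since $\Lambda_{u,i}$ is fixed, this concurrence forces the terminal and $\Lambda_u$ to have the same parameter.

Every moving line varies in a pencil, and we call the base point of the pencil an \emph{anchor}. On each fixed line we choose two general points as anchors. On each of $\Lambda_{u_1}=\{\phi=\sigma t\}$ and $\Lambda_{u_2}$ we choose a second general anchor. The former depends continuously on $t$, and is rational for rational $t$.

We refer to the position in which $t$ and all the variables vanish as the \emph{base position}.

\begin{lem}
\label{noacc}
In the base position, the only concurrences of three lines are those listed above. An anchor lies on a line only if it does so by construction.
\end{lem}
\begin{proof}
This is clear before the lines \eqref{wires} are added. We add them for one variable at a time. The line $\{\phi=0\}$ is general, so it creates no incidence.

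As $\sigma$ varies, $\Lambda_{u,i}$ rotates about $\{\phi=\psi_i=0\}$. So for general $\sigma$ it misses all other previous intersection points and anchors. As $\sigma\to\infty$, the point $\Lambda_{u,i}\cap\Lambda_{u,j}$ tends to the intersection of the $i$th and $j$th terminals. These belong to different equations, so no third line passes through that intersection. Moreover, $\Lambda_{u,i}\cap\Lambda_{u,j}$ lies on neither terminal, since it does not lie on $\Lambda_u$. Hence it lies on no third line for large $\sigma$, and therefore for general $\sigma$.
\end{proof}

For each line, choose a general point outside $\Pi$ as one more anchor, and take the plane spanned by the line and this point. Let $\mathcal B$ consist of these planes and $\Pi$. In the base position $\mathcal B$ is simple. Its multiple points are the triple points of the lines, since no four lines are concurrent and the new anchors are general. In particular, any seven planes of $\mathcal B\setminus\{\Pi\}$ have no four concurrent.

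Consider a first order deformation of $\mathcal B$ at $p\in M_t$ which fixes the anchors and preserves all incidences, including those with the anchors. It fixes $\Pi$, the fixed lines, $\Lambda_{u_1}$ and $\Lambda_{u_2}$. It is determined by the first order changes of the parameters of the moving lines, and the concurrences impose exactly the linearized equations \eqref{gates}. Since $M_t$ is clean,
\begin{align}
\label{anch}
\{\text{first order deformations of $\mathcal B$ with fixed anchors}\}=T_pM_t\otimes\C .
\end{align}

\subsection{A rigid arrangement}
The number of planes needed to fix the anchors grows as $t\to0$. We must therefore control their positions uniformly.

Let $(x,y,z)$ be affine coordinates on $\PP^3$, and put $f(s)=s^2+s$. Let $n$ be a multiple of $83$. The \emph{grid} $\mathcal G_n$ consists of the planes $B_0=\{z=0\}$, $B_1=\{z=\frac13\}$, and
\begin{gather*}
V_s=\{x=s+f(s)z\},\qquad H_s=\{y=s+f(s)z\},\\
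A_s=\{x+y=s+(f(s)+5)z\},
\end{gather*}
for $s\in\frac1n\Z\cap[0,1]$.

\begin{lem}
\label{grid}
The arrangement $\mathcal G_n$ is simple, and has no nonzero infinitesimal deformation. Except for three points on the line $B_0\cap B_1$, its vertices lie in a bounded subset of $\R^3$ which is independent of $n$.
\end{lem}
\begin{proof}
Two planes of the same family, with parameters $s\ne s'$, meet in a horizontal line at height
\begin{align}
\label{height}
z=-\frac{s-s'}{f(s)-f(s')}=-\frac1{s+s'+1}\in\big[-1,-\tfrac13\big].
\end{align}
The planes $V_s,H_{s'},A_{s''}$ meet where
\[
\big(f(s)+f(s')-f(s'')-5\big)z=s''-s-s',
\]
and the coefficient of $z$ is at most $-1$. Simplicity and the bound on the vertices follow from these two formulas.

Consider an infinitesimal deformation. Using projective transformations, we may assume that it fixes $B_0$, and also the traces on $B_0$ of the four planes $B_1,V_0,H_0,A_{1/n}$. Then it fixes the three base points of the families. The traces of $V_s,H_{s'},A_{s+s'}$ are concurrent. So if the trace of $A_s$ is fixed, then so are those of $V_s$ and $H_s$, and hence that of $A_{s+1/n}$. By induction all traces are fixed.

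The projective transformations which fix $B_0$ pointwise form a group of dimension four. Using it, we may also assume that $B_1,V_0,H_0$ are fixed. A one-parameter group remains, and it acts nontrivially. It is thus enough to show that the remaining deformations form a space of dimension at most one.

Such a deformation changes the coefficients of $z$ in the three families by functions $f_1(s),f_2(s),f_3(s)$. By \eqref{height}, two planes from one family and two from another are concurrent when their parameters have the same sum. Hence the divided difference of $f_i$ at $s,s'$ depends only on $s+s'$, and does not depend on $i$. Comparing the pairs $(s,s+\frac3n)$ and $(s+\frac1n,s+\frac2n)$ shows that $f_i$ is quadratic. Therefore
\[
f_1=f_2=\alpha s^2+\beta s,\qquad f_3=f_1+\gamma .
\]
Finally, $V_s,H_{s'},A_{s''},B_1$ are concurrent when $(s+2)^2+(s'+2)^2=(s''+2)^2+9$. Each such concurrence imposes the condition
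\[
\alpha(s^2+s'^2-s''^2)+\beta(s+s'-s'')=\gamma .
\]
The solutions $(1,0,0)$ and $\frac1{83}(65,26,2)$ give two independent conditions.
\end{proof}

Let $\Omega$ be the image of a small neighborhood of $(\frac14,\frac14,-\frac12)$ under the local diffeomorphism
\[
(s,s',z)\longmapsto\big(s+f(s)z,\ s'+f(s')z,\ z\big).
\]
Suppose that a rational plane $T$ meets $\Omega$, and is transverse there to the lines $V_s\cap H_{s'}$. For rational $s,s'$, the point $T\cap V_s\cap H_{s'}$ is rational. By \eqref{height} it also lies on $V_{s''}$, where $s''=-1/z-1-s$ is rational and close to $\frac34$. These points are dense in $T\cap\Omega$. So \emph{$T$ contains three non-collinear vertices of $\mathcal G_n$ when $n$ is sufficiently divisible}.

\subsection{Proof of Proposition~\ref{family}}
Take the coordinates $(x,y,z)$ to be general with respect to $\mathcal B$, and let $O$ be their origin. For each anchor $q$ in the base position, choose three general planes through the line $Oq$. These planes, together with $x=0$, $y=0$, $x+y=0$ and $z=0$, will be called the \emph{limit planes}.

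For a small rational $\rho>0$, replace $\mathcal G_n$ and $\Omega$ by their images under
\[
(x,y,z)\longmapsto(\rho^2x,\rho^2y,\rho z).
\]
Take a small rational $t\ne0$. Through each anchor $q$, choose three rational planes which meet only at $q$, which meet $\Omega$, and which tend to the three limit planes of $q$ as $\rho,t\to0$. This is possible because $\Omega$ is open and shrinks to $O$. The lines $V_s\cap H_{s'}$ tend to the $z$-axis, so they are transverse to the new planes. Choose $n$ so that each new plane contains three non-collinear vertices of the grid. Let $\mathcal C$ consist of the grid and the new planes, and for $p\in M_t$ put
\[
\cA_p=\mathcal B(p)\cup\mathcal C .
\]

As $\rho,t\to0$, the following hold uniformly in $n$, by Lemma~\ref{grid} and its proof.
\begin{itemize}
\item Each plane of $\mathcal C$ approaches a limit plane.
\item The intersection of two planes of $\mathcal C$ approaches $B_0\cap B_1$ or the intersection of two distinct limit planes. Call these the \emph{limit lines}. The limit is $Oq$ only for two planes chosen through $q$.
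\item Any three planes of $\mathcal C$ meet in a single point. Unless they are the three planes chosen through an anchor, this point approaches $O$ or the intersection of $B_0\cap B_1$ with a limit plane other than $z=0$. Call these the \emph{limit points}.
\end{itemize}
By the general choices, the following are true for $\mathcal B$ in the base position.
\begin{itemize}
\item No plane of $\mathcal B$ contains a limit point, and hence none contains a limit line.
\item The intersection of two planes of $\mathcal B$ lies in no limit plane. It meets no limit line, except possibly a line $Oq$ at $q$.
\item A vertex of $\mathcal B$ lies on a limit plane only if it is an anchor and the plane was chosen through it.
\end{itemize}
There are finitely many limit planes, lines and points. So the non-incidences persist when $\rho$, $t$ and all of the variables are small, independently of $n$. It follows that $\cA_p$ is simple, and that four planes taken from both $\mathcal B$ and $\mathcal C$ can be concurrent only at an anchor which they contain for all $p$. Together with Lemma~\ref{noacc}, this proves (1).

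By Lemma~\ref{grid}, an infinitesimal deformation of $\cA_p$ has a unique representative which fixes the grid. This representative fixes the other planes of $\mathcal C$, and hence the anchors, which are multiple points of $\cA_p$. So (2) follows from \eqref{anch}.

For (3), let $\cU$ be the intersection of a small ball about the origin with the affine space defined by $u_1=t$, $u_2=0$ and the equations (A). The radius can be chosen independently of $t$, so $\cU$ contains $M_t$ for small $t$. The planes are defined on all of $\cU$, and all incidences persist except for one at each equation (B).

Take a small ball in $\PP^3$ about the base position of this exceptional point. It can be chosen independently of $\rho,t,n$, so that it contains no anchor and meets only the four planes through that point. Let $\chi$ be a cutoff function supported in the ball and equal to $1$ near its center. Let $\ell(w)$ be a linear form, smooth in $w$, which defines the plane over the terminal $b=1+w$. Replace it by
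\[
(1-\chi)\,\ell(w)+\chi\,\ell(u+v+uv).
\]
This changes nothing over $M_t$, and it restores the concurrence over $\cU$. The change is $C^1$-small, so transversality away from the multiple point is preserved. \qed

\section{Completion of proofs}
\label{completion}

Let $\cA=\cA_p$ consist of the planes $\{\ell_i=0\}$, $1\le i\le m$. Let $Y$ be the blow-up of $\PP^3$ at the multiple points $c$. Write $E_c$ for the exceptional divisors, $m_c\ge4$ for the number of planes through $c$, and $D$ for the reduced total transform of $\cA$. Since $\cA$ is simple, $D$ has simple normal crossings.

For an integer $r\ge2$, let $\pi:F\to Y$ be the normalization of $Y$ in the field obtained by adjoining the $r$th roots of the $\ell_i/\ell_1$. Its Galois group is $G_0=H_1(Y\setminus D;\Z/r)$. This group is generated by the meridians $\gamma_i$ of the planes, with the single relation $\sum\gamma_i=0$.

\begin{lem}
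\label{three}
The threefold $F$ is smooth and simply connected. If $r$ is large, then $K_F$ is ample.
\end{lem}
\begin{proof}
The meridian of $E_c$ is the sum of the $\gamma_i$ over the planes through $c$. At most two strict transforms pass through any point of $E_c$, and some plane misses $c$. So the meridians of the components of $D$ through any point of $Y$ are independent over $\Z/r$. Locally, $\pi$ is therefore obtained by taking $r$th roots of the coordinates which define $D$. Hence $F$ is smooth, and
\begin{align}
\label{KF}
K_F=\pi^*\big(K_Y+(1-\tfrac1r)D\big).
\end{align}

A general plane meets $\cA$ in lines which have only double points. By Zariski's theorems on plane sections and on such line arrangements (see \cite[Chapter 4]{Dimca}), the group $\pi_1(Y\setminus D)$ is abelian. The fundamental group of $F\setminus\pi^{-1}(D)$ is then generated by the loops $r\gamma_i$. These bound discs in $F$, so $\pi_1(F)=1$.

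By \eqref{KF}, it remains to prove the ampleness of
\[
K_Y+D=(m-4)H-\sum_c(m_c-3)E_c ,
\]
where $H$ is the hyperplane class. If four independent forms are omitted, the product of the remaining $\ell_i$ is a section of this bundle.

These sections have no common zero. At a point outside the $E_c$, omit four forms which include all those vanishing there. At a point of $E_c$, omit one plane missing $c$ and three planes through $c$, including those whose strict transforms contain the point.

It is therefore enough to show that $K_Y+D$ has positive degree on every irreducible curve $\Sigma$. This is clear if $\Sigma\subset E_c$. Otherwise the image of $\Sigma$ lies in at most two of the planes, and meets some other plane at a point $q$. By Proposition~\ref{family}~(1), there are four independent planes which miss $q$. Use some of them to complete the planes containing the image of $\Sigma$ to four independent planes, and omit these four. The resulting section is not identically zero on $\Sigma$. It vanishes at the points over $q$, because all planes through $q$ other than those containing the image of $\Sigma$ were retained. So the degree is positive.
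\end{proof}

\begin{lem}
\label{defs}
The Kodaira--Spencer map of the family $F_p$ gives an isomorphism $T_pM\otimes\C\to H^1(F,T_F)^{G_0}$.
\end{lem}
\begin{proof}
The local description of $\pi$ gives $(\pi_*T_F)^{G_0}=T_Y(-\log D)$, as in \cite{Pardini}. So $H^1(F,T_F)^{G_0}=H^1(Y,T_Y(-\log D))$. This is the space of first order deformations of $Y$ together with all the components of $D$.

A first order deformation of $Y$ with its exceptional divisors is obtained by moving the centers in $\PP^3$. Since $H^1(Y,\mathcal O)=0$, the strict transform of a plane deforms as the strict transform of a plane through the corresponding centers. Thus this space is the space of infinitesimal deformations of $\cA_p$, and Proposition~\ref{family}~(2) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
We may assume that $\dim M\ge1$, since otherwise a product of simply connected K\"ahler--Einstein threefolds suffices. Ampleness is open in families and $M$ is compact, so one value of $r$ works in Lemma~\ref{three} for all $p$. The threefolds $F_p$ form a smooth bundle $\cF\to M$.

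By Proposition~\ref{family}~(3), the blow-ups and the branched covers can be formed over all of $\cU$ in the smooth category. Indeed, the local description of the cover uses only complex-valued defining functions with independent differentials. This gives a proper submersion over the convex set $\cU$, which is a trivial bundle by Ehresmann's theorem. Hence $\cF\cong M\times F$ as a smooth bundle, and
\[
X_N\cong M\times F^N .
\]

The forms $\ell_i^p$ are real, so complex conjugation lifts to the fibers of $\cF$. Together with $G_0$, it generates a finite group $G=G_0\rtimes\Z/2$. By the theorem of Aubin and Yau \cite{Aubin, Yau}, each $F_p$ has a unique K\"ahler metric $g_p$ with $Ric(g_p)=-g_p$. It is $G$-invariant by uniqueness, and smooth in $p$ by the implicit function theorem. We claim that this family is admissible.

We use Koiso's description of $L$ on a K\"ahler--Einstein manifold with $Ric=-g$; see \cite{Koiso} and \cite[Section 12.H]{Besse}. The operator preserves the Hermitian and the anti-Hermitian tensors. On the former, it corresponds to the Hodge Laplacian plus $2$ on real $(1,1)$-forms. On the latter, it corresponds to a positive multiple of the $\bar\partial$-Laplacian on $(0,1)$-forms with values in $T_F$. Thus $L_{g_p}\ge0$, and its kernel embeds naturally in $H^1(F,T_F)$. Conjugation acts on $H^1(F,T_F)^{G_0}$ as an antilinear involution. So Lemma~\ref{defs} gives
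\[
\dim_\R(\ker L_{g_p})^G\le\dim M .
\]

It remains to check that $\kappa$ is injective. Suppose that $\kappa_\xi=0$. Then the metric, and hence its connection, has zero derivative along $\tilde\xi$. The derivative $\dot J$ of the complex structure is therefore parallel, so it commutes with the curvature. Contracting the curvature with the K\"ahler form gives a nonzero multiple of $J$, so $\dot J$ commutes with $J$. It also anticommutes with $J$, and hence $\dot J=0$. The Kodaira--Spencer class of $\xi$ then vanishes, and $\xi=0$ by Lemma~\ref{defs}.

The family is therefore admissible. Theorem~\ref{thm1} gives a metric with $Ric(g)=-g$ on $M\times F^N$ for all sufficiently large $N$.
\end{proof}

\end{document}
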